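\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conjecture}[theorem]{Conjecture}
\DeclareMathOperator{\cro}{cr}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}

\title{Random immersions and Albertson's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Albertson conjectured that a graph of chromatic number $r$ cannot be drawn in the plane with fewer crossings than $K_r$. So far this has been verified only for small values of $r$, most recently for $r\le 29$. We prove it for every $r\ge 25$. Together with Cranston's theorem for $r\le 24$, this settles the conjecture. In fact, we show that for $r\ge 25$ the only $r$-critical graph with crossing number at most that of $K_r$ is $K_r$ itself. The proof uses immersions of complete graphs whose branch vertices are chosen at random.
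\end{abstract}
\maketitle

\section{Introduction}
The \emph{crossing number} $\cro(G)$ of a graph $G$ is the least number of crossings in a drawing of $G$ in the plane. In 2007, Albertson conjectured that $\chi(G)\ge r$ implies $\cro(G)\ge \cro(K_r)$. For $r=5$ this is the Four Colour Theorem. It was proved for $r=6$ by Oporowski and Zhao~\cite{OZ}, for $r\le 12$ by Albertson, Cranston and Fox~\cite{ACF}, for $r\le 16$ by Bar\'at and T\'oth~\cite{BT}, for $r\le 18$ by Ackerman~\cite{Ack} and for $r\le 24$ by Cranston~\cite{Cra}. A recent preprint of Cao and Mehat~\cite{CM} treats $r\le 29$.

It is enough to consider \emph{$r$-critical} graphs, that is, $r$-chromatic graphs all of whose proper subgraphs are $(r-1)$-colourable. For general $r$, the known results restrict the order $n$ of a critical counterexample. Cranston~\cite{Cra} excluded $n\ge 2.82r$ and $1.228r\le n\le 1.768r$. Fox, Pach and Suk~\cite{FPS} used immersions to exclude $n\le (1.64-o(1))r$ for large $r$. The main difficulty is near $n=2r$, where a critical graph may have too few edges for the known forms of the crossing lemma to suffice. Our main result covers all orders.

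\begin{theorem}\label{thm:main}
Let $r\ge 25$. Every $r$-critical graph $G\ne K_r$ satisfies $\cro(G)>\cro(K_r)$.
\end{theorem}

Since the cases $r\le 24$ are proved in~\cite{Cra}, it follows that Albertson's conjecture holds for every $r$. The proof of Theorem~\ref{thm:main} does not depend on that paper. Nor does it use the Harary--Hill formula for $\cro(K_r)$, a proof of which was recently announced~\cite{OAI}; we need only the classical upper bound.

Our starting point is the method by which Gir\~ao and Hancock~\cite{GH} found $1$-immersions in tournaments. They select a constant proportion of the vertices at random as branch vertices, keep the edges already present between them, and replace each missing edge by a path of length $2$. A Hall-type lemma keeps their paths edge-disjoint. For crossing numbers, as in Leighton's embedding method~\cite{Lei}, it suffices to bound the expected number of paths on each edge. This gives the first half of Theorem~\ref{thm:main}.

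\begin{theorem}\label{thm:small}
Let $r\ge 25$ and let $G$ be an $r$-critical graph on $n$ vertices, where $r<n\le r+3(r-1)/7$. Then $\cro(G)>\cro(K_r)$.
\end{theorem}

For larger graphs we replace the missing edges by Kempe chains. A second random choice of branch vertices then lets us add the crossings forced by the immersion to those forced by the density of the graph.

\begin{theorem}\label{thm:large}
Let $r\ge 25$ and let $G$ be an $r$-critical graph on $n>r+3(r-1)/7$ vertices. Then $\cro(G)>\cro(K_r)$.
\end{theorem}

We note that Kempe chains around a vertex of small degree were used to build immersions by Oporowski and Zhao~\cite{OZ} and by Gauthier, Le and Wollan~\cite{GLW}, and they also appear in~\cite{CM}. Applying a linear crossing inequality to a random subgraph is standard in this area, see~\cite{BT,Ack,Cra}.

\subsection{Notation and organisation}
All graphs are finite and simple. We write $d(x)$ for the degree of a vertex $x$, and $(n)_4:=n(n-1)(n-2)(n-3)$. A drawing with $\cro(G)$ crossings is \emph{optimal}; in such a drawing every crossing involves two edges with four distinct ends. Restricting an optimal drawing of $K_n$ to $r$ random vertices gives
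\begin{equation}\label{eq:mono}
\cro(K_n)/(n)_4\ge \cro(K_r)/(r)_4\qquad(n\ge r\ge 4).
\end{equation}
We use $\cro(K_7)=9$ and Hill's upper bound (see~\cite{Guy}), which implies
\begin{equation}\label{eq:hill}
64\cro(K_r)\le (r-1)^2(r-3)^2\le (r-2)^4\qquad (r\ge 3).
\end{equation}

Gallai~\cite{Gal} proved that a $k$-critical graph with connected complement has at least $2k-1$ vertices. Let $G$ be $r$-critical with $n=r+p$ vertices, and let $C_1,C_2,\dots$ be the vertex sets of the components of its complement. Each $G[C_i]$ is $r_i$-critical for some $r_i$, so it has minimum degree at least $r_i-1$, and $\sum_i r_i=r$. Putting $p_i:=|C_i|-r_i$, we obtain
\begin{equation}\label{eq:gallai}
\begin{gathered}
\textstyle\sum_i p_i=p,\qquad |C_i|\le 2p_i+1,\\
\text{and each vertex of $C_i$ has at most $p_i$ non-neighbours.}
\end{gathered}
\end{equation}

Theorems~\ref{thm:small} and~\ref{thm:large} are proved in Sections~\ref{sec:small} and~\ref{sec:large} respectively. Section~\ref{sec:end} contains two open problems.

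\section{Proof of Theorem~\ref{thm:small}}\label{sec:small}
The plan is as follows. By~\eqref{eq:gallai}, the graph $G$ has few non-edges, and the ends of each have many common neighbours. We route every non-edge through a random common neighbour and then keep $r$ random branch vertices. The second step removes more crossings than the first creates. We begin by estimating the cost of the first step.

\begin{lemma}\label{lem:route}
Let $G$ have $n$ vertices and $f$ non-edges. Independently for each non-edge, choose a path of length $2$ between its ends, with the middle vertex uniform in some set of at least $w$ common neighbours. If every edge lies on at most $\ell$ of these paths in expectation, then
\[
\cro(K_n)\le (1+\ell)^2\cro(G)+\frac{fn}{2}+\frac{f^2}{2w}.
\]
\end{lemma}

\begin{proof}
Take an optimal drawing of $G$, and draw each non-edge closely along its path. Outside small discs around the vertices, curves following the same edge run parallel. Let $X_e$ be the number of paths using the edge $e$. A crossing between $e$ and $e'$ becomes $(1+X_e)(1+X_{e'})$ crossings. As $e$ and $e'$ are disjoint, no path uses both. By independence, this product has expectation at most $(1+\ell)^2$.

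Up to a homeomorphism of the disc around a vertex, we may draw the $n-1$ curves ending there as equally spaced radii, and the curves passing through as chords in general position. Each chord crosses at most $n/2$ radii, and two chords cross at most once. There are $f$ chords in total, and two given paths have the same middle vertex with probability at most $1/w$. Taking expectations proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:small}]
Write $n=r+p$, $m:=r-1\ge 24$ and $z:=p/m\in(0,3/7]$. By~\eqref{eq:gallai}, the number of non-edges satisfies $f\le p(p+1/2)$. For a non-edge inside $C_i$, choose the middle vertex uniformly from $V(G)\setminus C_i$. This set has at least $w:=m-p$ vertices. An edge inside some $C_i$ lies on no path. An edge between $C_i$ and $C_j$ lies on at most $(p_i+p_j)/w\le p/w$ paths in expectation. So Lemma~\ref{lem:route} applies with $1+\ell=1/(1-z)$.

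We have $f\le z(3/7+1/48)m^2\le 0.45zm^2$, $n/2\le 0.736m$ and $f/(2w)\le 0.169m$. Hence
\[
\cro(K_n)\le (1-z)^{-2}\cro(G)+0.41zm^3.
\]
On the other hand, $\log(1+p/t)$ is convex and decreasing in $t$, so~\eqref{eq:mono} gives $\cro(K_n)\ge (1+z)^4\cro(K_r)$. For $0\le z\le 3/7$ we have $3-2z\le (6+4z)(1-z)^2$, and therefore
\[
(1-z)^{-2}=1+2z+\frac{z^2(3-2z)}{(1-z)^2}\le (1+z)^4-2z.
\]
Thus $\cro(G)\le\cro(K_r)$ would imply $2\cro(K_r)\le 0.41m^3$. But~\eqref{eq:mono} gives $\cro(K_r)\ge 9(r)_4/(7)_4\ge 0.23m^3$ for $r\ge 25$, a contradiction.
\end{proof}

\section{Proof of Theorem~\ref{thm:large}}\label{sec:large}
We start with an outline. Let $G$ have minimum degree $r-1+s$. If $s$ is larger than about $0.08r$, then the density of $G$ already forces enough crossings. In any case, Kempe chains give an immersion of $K_{r-s}$, and a vertex lying on many of its paths must have large degree. Neither source of crossings suffices alone, so we use both. We delete about a quarter of the branch vertices at random, together with their paths. This destroys about two thirds of the crossings of the immersion, yet it leaves a graph dense enough to supply the rest.

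Four lemmas are needed. The first is a form of the crossing lemma for dense graphs. It rests on a theorem of B\"ungener and Kaufmann~\cite{BK}: every graph $G$ with $n\ge3$ vertices and $m$ edges satisfies
\begin{equation}\label{eq:BK}
\cro(G)\ge 5m-b(n-2),\qquad\text{where } b:=203/9.
\end{equation}
Define
\[
\Lambda(D,a):=D^3\left(0.24D+\tfrac{4}{15}a\right).
\]

\begin{lemma}\label{lem:dense}
Let $G$ be a (possibly random) graph on $n$ vertices with expected average degree $d$, and let $15\le D\le d-2/5$. Then
\begin{enumerate}[(i)]
\item $64\,\E\cro(G)\ge 0.291D^3n$;
\item $64\,\E\cro(G)\ge\Lambda(D,a)$ whenever $a\le n-7/4$ and $1.21D\le a\le 2.2D$.
\end{enumerate}
\end{lemma}

\begin{proof}
By~\eqref{eq:BK}, every graph $H$ satisfies $\cro(H)\ge 5e(H)-b|V(H)|$. Keeping each vertex of $G$ independently with probability $q:=0.6b/D<1$ gives $q^4\,\E\cro(G)\ge 5q^2Dn/2-bqn$, and (i) follows.

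For (ii), let $y:=(n-7/4)/D\ge a/D$. It suffices to show that
\[
64\,\E\cro(G)\ge D^4\left(0.24+\tfrac4{15}\min\{y,2.2\}\right).
\]
For $y\ge 2.85$ this follows from (i). Otherwise, choose $k$ from the table below and note that $k\le 15y\le n$. Applying~\eqref{eq:BK} to $k$ random vertices gives
\[
64\,\E\cro(G)\ge n(n-2)(n-3)\bigl(Ad-B(n-1)\bigr),
\]
where
\[
A:=\frac{160}{(k-2)(k-3)},\qquad B:=\frac{64b}{k(k-1)(k-3)}.
\]
We have $3B/4\le 2A/5$ as $k\ge16$, and $n(n-2)(n-3)\ge(n-7/4)^3$ as $n\ge 11$. So the bound is at least $D^4g(y)$, where $g(y):=y^3(A-By)$. The function $g$ is concave for $y\ge A/(2B)$, and hence on the interval in each row. It therefore suffices to compare it with the target at the two ends. The target is $0.24+4y/15$, except in the last row, where it is $0.24+4\cdot2.2/15$.
\begin{center}
\begin{tabular}{c|c|c|c}
$k$ & range of $y$ & $g$ at the ends is at least & target is at most\\ \hline
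16 & $[1.21,1.46]$ & $0.5656,\ 0.6336$ & $0.5627,\ 0.6294$\\
19 & $[1.46,1.65]$ & $0.6319,\ 0.6870$ & $0.6294,\ 0.6800$\\
21 & $[1.65,1.80]$ & $0.6862,\ 0.7239$ & $0.6800,\ 0.7200$\\
23 & $[1.80,1.95]$ & $0.7242,\ 0.7622$ & $0.7200,\ 0.7600$\\
25 & $[1.95,2.10]$ & $0.7633,\ 0.8015$ & $0.7600,\ 0.8000$\\
27 & $[2.10,2.25]$ & $0.8032,\ 0.8415$ & $0.8000,\ 0.8400$\\
30 & $[2.25,2.85]$ & $0.8357,\ 0.8448$ & $0.8267,\ 0.8267$
\end{tabular}
\end{center}
This proves (ii).
\end{proof}

The next lemma provides the immersion. The key point is the degree bound (b).

\begin{lemma}\label{lem:kempe}
Let $G$ be $r$-critical with minimum degree $r-1+s$, where $0\le s\le r-2$. There are a set $S$ of $r-s$ vertices and edge-disjoint paths $P_{uw}$, one joining each pair $u,w\in S$, with no internal vertices in $S$, such that the following hold. Here $j(x)$ denotes the number of paths having $x$ as an internal vertex.
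\begin{enumerate}[(a)]
\item Paths with no common end are vertex-disjoint, and $P_{uw}$ is the edge $uw$ whenever this edge exists.
\item Every vertex $x$ satisfies $d(x)\ge r-2+j(x)$.
\item At least $2s$ vertices outside $S$ have $j(x)=0$.
\item If $j(x)>0$, then all paths through $x$ have a common end which is not adjacent to $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $v$ have minimum degree, and fix a proper $(r-1)$-colouring $c$ of $G-v$. In any such colouring every colour appears on $N(v)$. So at least $r-1-s$ colours appear there exactly once. Let $S$ consist of $v$ and $r-1-s$ of its neighbours having such colours. The paths at $v$ are single edges.

Let $u,w\in S\setminus\{v\}$ have colours $I$ and $J$. Starting from $c$, repeatedly give a colour outside $\{I,J\}$ to a vertex other than $u,w$ that is coloured $I$ or $J$, for as long as the colouring can be kept proper. This does not affect $N(v)$. In the final colouring some path coloured with $I$ and $J$ joins $u$ to $w$, since otherwise a Kempe interchange would remove $I$ from $N(v)$. Let $P_{uw}$ be a shortest such path.

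Every edge of $P_{uw}$ joins the colour classes $I$ and $J$ of $c$, and no internal vertex lies in $N(v)\cup\{v\}$. Hence the paths are edge-disjoint and avoid $S$ internally, and (a) holds. The $2s$ vertices of $N(v)\setminus S$ give (c). All paths through $x$ end at the vertex of $S$ with colour $c(x)$, which gives (d).

Part (b) is clear if $j(x)=0$. Otherwise, let $c(x)=I$, and let $\mu$ be the number of colours other than $I$ which $c$ does not use on $N(x)$. Consider a path through $x$ with colours $I$ and $J$. At the end of the process which defined it, $x$ could not be recoloured, so all $\mu$ missing colours had appeared on $N(x)$. The neighbours which received them originally had colour $J$, as did the two neighbours of $x$ on the path. So $x$ has at least $\mu+2$ neighbours of colour $J$ in $c$. Different paths through $x$ have different colours $J$, and thus
\[
d(x)\ge (r-2-\mu)+j(x)(\mu+1)\ge r-2+j(x).\qedhere
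\]
\end{proof}

Paths with a common end may cross one another, either along their edges or at shared vertices. Removing one such crossing can turn another into a crossing between paths with no common end. For this reason we do not use the monotonicity of the crossing number under such immersions that is invoked in~\cite{OZ,CM}, and we account for these crossings explicitly.

\begin{lemma}\label{lem:untangle}
Take $S$ and the paths from Lemma~\ref{lem:kempe}, and fix an optimal drawing of $G$. Let $X_4$ and $X_3$ count the crossings between edges of two distinct paths which have no common end and one common end, respectively. Let $Q:=\sum_x\binom{j(x)}2$. Then
\[
\cro(K_{|S|})\le X_4+\tfrac23(X_3+Q).
\]
\end{lemma}

\begin{proof}
Regard the paths as curves. Perturb them near each internal vertex so that any two curves through it cross there at most once. This creates at most $Q$ crossings, each between curves with a common end.

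For $u\in S$, we \emph{untangle $u$} by repeating the following operations while possible. If a curve ending at $u$ crosses itself, we delete the resulting loop. If two curves ending at $u$ cross, we exchange their segments between $u$ and the crossing, and separate them at that point. Each operation removes a crossing, creates none, and alters only curves ending at $u$. When we stop, no crossing has both of its strands on curves ending at $u$.

Untangle all vertices of $S$ in a uniformly random order. The result is a drawing of $K_{|S|}$. Every original self-crossing disappears. An original crossing between the curves $uw$ and $uw'$ disappears if $u$ precedes both $w$ and $w'$, since then these curves are unchanged until the turn of $u$. This happens with probability $1/3$, and the lemma follows by taking expectations.
\end{proof}

The last lemma compares complete graphs of different orders, using the standard duplication of a vertex.

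\begin{lemma}\label{lem:clone}
Let $10\le\alpha\le r$ and $(\alpha+3)/2\le t\le\alpha$, and put $\theta:=1-(t)_4/(\alpha)_4$. Then
\[
64\bigl(\cro(K_r)-\theta\cro(K_\alpha)\bigr)\le (r-7/4)^4-(\alpha-7/4)^4+(t-7/4)^4.
\]
\end{lemma}

\begin{proof}
In an optimal drawing of $K_m$, some vertex has at most $4\cro(K_m)/m$ crossings on its edges. Place a twin beside it and join the two by an uncrossed edge. Let the other edges of the twin follow those of the original vertex, half of them leaving on each side. Near the two vertices this creates
\[
\binom{\lfloor (m-1)/2\rfloor}2+\binom{\lceil (m-1)/2\rceil}2\le\frac{(m-2)^2}4
\]
crossings. So by~\eqref{eq:hill}, for $m\ge 10$,
\begin{align*}
16\bigl(\cro(K_{m+1})-\cro(K_m)\bigr)&\le (m-2)^2(m+4/m)\\
&\le (m-5/4)^3\le\int_{m-7/4}^{m-3/4}z^3\,dz.
\end{align*}
Summing over $m$ gives $64(\cro(K_r)-\cro(K_\alpha))\le (r-7/4)^4-(\alpha-7/4)^4$. Also,~\eqref{eq:hill} gives $64\cro(K_\alpha)/(\alpha)_4\le 1-2/\alpha$. Since $t-3/2\ge\alpha/2$, we get
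\[
64(1-\theta)\cro(K_\alpha)\le (t-3/2)^4\Bigl(1-\frac1{t-3/2}\Bigr)\le (t-7/4)^4.
\]
Adding the two bounds completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:large}]
Suppose for a contradiction that $\cro(G)\le\cro(K_r)$. Then $64\cro(G)\le (r-2)^4$ by~\eqref{eq:hill}. Let $G$ have minimum degree $\delta=r-1+s$. We have $s\le r-2$, since otherwise Lemma~\ref{lem:dense}(i) with $D=2r-3$ gives a contradiction. Take $S$ and the paths from Lemma~\ref{lem:kempe}, let $Q$ be as in Lemma~\ref{lem:untangle}, and put $\alpha:=|S|=r-s$. Set
\[
R:=r-\frac74,\qquad \eps:=\frac1R\le\frac4{93},\qquad \nu:=\frac{n-7/4}{R}>\frac{10}7,\qquad \sigma:=\frac sR,
\]
and
\[
\psi:=0.3\bigl(\min\{\nu,2\}-1.73\bigr)\le 0.081,\qquad M:=R\max\{\nu,2\}.
\]
Finally, let $W:=\sum_x\omega(x)$, where $\omega(x):=\max\{0,j(x)-s-1\}$. By Lemma~\ref{lem:kempe}(b), every vertex satisfies $d(x)\ge\delta+\omega(x)$.

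Our first claim says that $s$ and $W$ are small.

\begin{claim}\label{cl:degree}
We have $\psi>0$ and $Ms+W\le 2\psi R^2-R$.
\end{claim}

Assume this for now, and put $\xi:=\psi-\sigma$. Since $M\ge 2R$, the claim gives $\xi\ge\eps/2$. By Lemma~\ref{lem:kempe}(d) we have $j(x)\le\alpha-1$, and so
\[
j(x)(j(x)-1)\le s(s+1)+\omega(x)(r-1).
\]
At most $n-2\le M$ vertices have $j(x)>0$. Hence
\begin{align*}
2Q&\le Ms(s+1)+W(r-1)\\
&\le 2Rs(s+1)+(Ms+W-2Rs)(r-1).
\end{align*}
By the claim, $Q/R^3\le\sigma(\sigma+\eps)+(\xi-\eps/2)(1+3\eps/4)$. As $32\eps\le1.38$ and $\sigma\le0.081$, this yields
\begin{equation}\label{eq:Q}
32Q/R^4\le 1.38\sigma^2+1.43\xi-0.6\eps.
\end{equation}

Let $h:=\lfloor r/4\rfloor$ and $t:=\alpha-h$. Write $h/R=1/4+\eta$. Then
\[
-0.0135\le-5\eps/16\le\eta\le7\eps/16\le0.019.
\]
Choose a $t$-element set $T\subseteq S$ uniformly at random. Obtain $G_T$ from $G$ by deleting $S\setminus T$, together with the edges of every path that has an end in $S\setminus T$.

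We have $\alpha\ge0.919R+2$, $h\le(R+7/4)/4$ and $R\ge23.25$. So for $i=0,1,2,3$, the numbers $1-h/(\alpha-i)$ are at least $0.727$, $0.72$, $0.707$ and $0.693$, respectively. Therefore
\[
\tau:=\frac t\alpha\ge0.727,\qquad \tau_2:=\frac{t(t-1)}{\alpha(\alpha-1)}\ge\frac12,\qquad \theta:=1-\frac{(t)_4}{(\alpha)_4}\le\frac34.
\]

Our second claim says that $G_T$ still has many crossings. Put
\[
D_1:=0.873+0.57\sigma-0.42\eta,\qquad a_1:=1.48+\tfrac{10}3\psi-\eta.
\]

\begin{claim}\label{cl:rest}
We have $64\,\E\cro(G_T)/R^4\ge\Lambda(D_1,a_1)-0.6\eps$.
\end{claim}

We now deduce the theorem. Consider the drawing in Lemma~\ref{lem:untangle}. A crossing counted by $X_4$ is absent from the induced drawing of $G_T$ with probability $\theta$. If a set of four vertices is not contained in $T$, then at least three of its four triples are not contained in $T$. So a crossing counted by $X_3$ is absent with probability at least $3\theta/4$. By Lemma~\ref{lem:untangle} and $\theta\le 3/4$,
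\begin{align*}
\cro(G)&\ge\E\cro(G_T)+\theta\bigl(X_4+\tfrac34X_3\bigr)\\
&\ge\E\cro(G_T)+\theta\cro(K_\alpha)-Q/2.
\end{align*}
Combining this with Claim~\ref{cl:rest}, Lemma~\ref{lem:clone} and~\eqref{eq:Q}, we find that $\cro(G)\le\cro(K_r)$ implies
\begin{equation}\label{eq:final}
\Lambda(D_1,a_1)\le 1-(1-\sigma)^4+(3/4-\sigma-\eta)^4+1.38\sigma^2+1.43\xi.
\end{equation}

We show that~\eqref{eq:final} is false. For all $\eta\in[-0.0135,0.019]$ we have $D_1\le0.925$ and $a_1\le1.764$. For positive $D\le0.925$ and $a\le1.764$,
\begin{equation}\label{eq:partial}
0\le\partial\Lambda/\partial D\le1.97\qquad\text{and}\qquad 0\le\partial\Lambda/\partial a\le0.212.
\end{equation}
So as $\eta$ increases, the left side of~\eqref{eq:final} decreases at rate at most $0.42\cdot1.97+0.212<1.04$. The right side decreases at rate at least $4\cdot0.65^3>1.09$. Hence~\eqref{eq:final} also holds with $\eta=-0.0135$. For this value, the left side is at least
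\[
(0.6783+1.32\sigma)(0.6091+1.025\sigma+0.888\xi)\ge0.413+1.499\sigma+0.602\xi.
\]
The right side is at most
\[
0.34+2.22\sigma-2.5\sigma^2+\sigma^3+1.38\sigma^2+1.43\xi\le0.34+2.22\sigma+1.43\xi.
\]
It follows that
\[
0.073\le0.721\sigma+0.828\xi\le0.828\psi<0.068,
\]
a contradiction. We are left with the two claims.

\begin{proof}[Proof of Claim~\ref{cl:degree}]
Suppose that the claim fails, and let $\psi_+:=\max\{\psi,0\}$. Then
\begin{equation}\label{eq:fail}
Ms+W>2\psi_+R^2-R.
\end{equation}
Let $d$ be the average degree of $G$. We will find $D_0\ge1$ with $d-2/5\ge D_0R-1/4$. This allows us to apply Lemma~\ref{lem:dense} with $D=D_0(r-2)$, and with any admissible $a\le\nu(r-2)$. In each case the lemma will give $64\cro(G)>(r-2)^4$, which is a contradiction.

First suppose that $\nu\le2$. Let $p:=n-r=(\nu-1)R$, and let $f$ be the number of non-edges. Each set $C_i$ in~\eqref{eq:gallai} contains a vertex with $j(x)=0$, by Lemma~\ref{lem:kempe}(d). This vertex has at most $p_i$ non-neighbours. There are at most $2p_i$ other vertices $x\in C_i$, and each has at most $p-s-\omega(x)$ non-neighbours. Since $p\le R$ and $M=2R$, inequality~\eqref{eq:fail} gives $2ps+W\ge2p\psi_+R-p$. Therefore
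\[
2f\le 2p(p-s)+p-W\le 2p(p-\psi_+R)+2p.
\]
Put $D_0:=\nu-2(\nu-1)(\nu-1-\psi_+)/\nu$. As $n=\nu R+7/4$ and $(\nu-1-\psi_+)/\nu\ge0.3$, we have
\[
\frac{2p(p-\psi_+R)}n=(\nu-D_0)R-\frac{7p}{2n}\cdot\frac{\nu-1-\psi_+}{\nu}\le(\nu-D_0)R-\frac pn.
\]
Thus
\[
d-\frac25=\nu R+0.35-\frac{2f}n\ge D_0R+0.35-\frac pn\ge D_0R-\frac14.
\]

Explicitly, $D_0=4-\nu-2/\nu$ on $[10/7,1.73]$, and $D_0=2.362-0.4\nu-0.962/\nu$ on $[1.73,2]$. In particular, $1.08\le D_0\le1.172$ and $1.21\le\nu/D_0\le2$. On each of these two intervals, $\Lambda(D_0,\nu)$ is a product of positive concave functions of $\nu$, so its minimum is attained at an end. At $\nu=10/7$, $1.73$ and $2$, it exceeds $1.064$, $1.007$ and $1.001$, respectively. So Lemma~\ref{lem:dense}(ii) gives $64\cro(G)>(r-2)^4$.

Now suppose that $\nu>2$, and put $D_0:=1+0.162/\nu$. Since $M=\nu R\le n$, inequality~\eqref{eq:fail} gives
\[
s+\frac Wn\ge\frac{0.162R^2-R}n\ge\frac{0.162R}\nu-0.571.
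\]
Hence $d-2/5\ge R+0.35+s+W/n\ge D_0R-1/4$. There are three cases.
\begin{itemize}
\item If $\nu\ge3$, we use Lemma~\ref{lem:dense}(i) and $0.291\nu D_0^3\ge0.291(\nu+0.486)>1$.
\item If $2.2D_0\le\nu<3$, we use Lemma~\ref{lem:dense}(ii) and $\Lambda(D_0,2.2D_0)\ge0.826\cdot1.054^4>1$.
\item If $2<\nu<2.2D_0$, we use Lemma~\ref{lem:dense}(ii) with $a=\nu(r-2)$. The function $\Lambda(D_0,\nu)$ exceeds $1$ at $\nu=2$. Its derivative on $[2,3]$ is at least
\[
\tfrac4{15}D_0^3-0.0405D_0^2(0.96D_0+0.8\nu)>0,
\]
so $\Lambda(D_0,\nu)>1$.
\end{itemize}
In every case $64\cro(G)>(r-2)^4$, as required.
\end{proof}

\begin{proof}[Proof of Claim~\ref{cl:rest}]
Let $L:=\sum_xj(x)$. The paths contain $\binom\alpha2+L$ edges, including all edges inside $S$, and each of these survives in $G_T$ with probability $\tau_2$. Exactly $C:=\sum_{x\in S}d(x)-\alpha(\alpha-1)$ other edges meet $S$, and each survives with probability $\tau$. The remaining $\frac12\bigl(\sum_{x\notin S}d(x)-2L-C\bigr)$ edges always survive. Since $\alpha(\alpha-1)(1-2\tau+\tau_2)=h(h-1)$, we obtain
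\[
2\,\E e(G_T)=\sum_{x\notin S}\bigl(d(x)-2(1-\tau_2)j(x)\bigr)+(2\tau-1)\sum_{x\in S}d(x)+h(h-1).
\]
By $\tau_2\ge1/2$ and Lemma~\ref{lem:kempe}(b) and (c), the first sum is at least $(n-\alpha)(r-2)+2s(s+1)$. The second term is at least $(\alpha-2h)\delta$. Hence
\[
2\,\E e(G_T)\ge(n-h)(r-2)-\Delta R^2,
\]
where $\Delta R^2:=h(r-1-h)-(r+s-2h)(s+1)$. That is,
\[
\Delta=\bigl(\tfrac14+\eta\bigr)\bigl(\tfrac34-\eta+\tfrac34\eps\bigr)-\bigl(\tfrac12+\sigma-2\eta+\tfrac74\eps\bigr)(\sigma+\eps).
\]

The graph $G_T$ has $n-h$ vertices. As $\nu\ge1.73+10\psi/3$, we have $n-h-7/4\ge a_1R$. In particular, $n-h\ge\beta R$, where $\beta:=1.48+\frac{10}3\sigma-\eta+\frac74\eps$. Put
\[
\Gamma:=0.127-0.57\sigma+0.42\eta-0.35\eps>0.
\]
Expanding both $\beta\Gamma$ and $\Delta$ gives
\begin{align*}
\beta\Gamma-\Delta\ge{}&0.00046+\sigma(0.079-0.9\sigma)+(0.01675\eps-0.0054\eta)\\
&+\sigma(0.585\eps-0.03\eta)+0.58\eta^2+\eps(1.1375\eps-1.665\eta).
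\end{align*}
Every term on the right is non-negative, because $\sigma\le0.081$ and $\eta\le7\eps/16$. So the expected average degree $d'$ of $G_T$ satisfies
\[
d'-2/5\ge r-2-2/5-\Gamma R=(D_1-0.3\eps)R.
\]
We have $0.85\le D_1-0.3\eps\le0.925$ and $1.46\le a_1\le1.764$. Thus Lemma~\ref{lem:dense}(ii) applies with $D=(D_1-0.3\eps)R$ and $a=a_1R$. Using~\eqref{eq:partial}, we conclude that
\[
64\,\E\cro(G_T)/R^4\ge\Lambda(D_1-0.3\eps,a_1)\ge\Lambda(D_1,a_1)-0.6\eps.\qedhere
\]
\end{proof}
This completes the proof of Theorem~\ref{thm:large}.
\end{proof}

\section{Concluding remarks}\label{sec:conclusion}\label{sec:end}
Our argument uses the chromatic number in two places, through Gallai's theorem and through Kempe chains. Neither tool is available in this form for list colourings. The list version of Albertson's conjecture fails for $r=5$, since some planar graphs are not $4$-choosable, but we expect it to hold for large $r$.

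\begin{conjecture}
For all sufficiently large $r$, every graph with list chromatic number at least $r$ has crossing number at least $\cro(K_r)$.
\end{conjecture}

One may also ask whether degrees alone suffice asymptotically. Lemma~\ref{lem:dense} gives the following statement for graphs with at least $2.85r$ vertices, and it would be interesting to remove this restriction.

\begin{conjecture}
Every graph with minimum degree at least $r$ has crossing number at least $(1-o(1))\cro(K_r)$ as $r\to\infty$.
\end{conjecture}

\begin{thebibliography}{99}

\bibitem{Ack} E.~Ackerman, \emph{On topological graphs with at most four crossings per edge}, Comput. Geom. \textbf{85} (2019), 101574.

\bibitem{ACF} M.~O. Albertson, D.~W. Cranston, and J.~Fox, \emph{Crossings, colorings, and cliques}, Electron. J. Combin. \textbf{16} (2009), R45.

\bibitem{BT} J.~Bar\'at and G.~T\'oth, \emph{Towards the Albertson conjecture}, Electron. J. Combin. \textbf{17} (2010), R73.

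\bibitem{BK} A.~B\"ungener and M.~Kaufmann, \emph{Improving the crossing lemma by characterizing dense 2-planar and 3-planar graphs}, Proc. 32nd International Symposium on Graph Drawing and Network Visualization (GD 2024).

\bibitem{CM} S.~Cao and S.~S. Mehat, \emph{Albertson's conjecture for chromatic numbers at most 29}, arXiv:2609.04771 (2026).

\bibitem{Cra} D.~W. Cranston, \emph{Progress on Albertson's conjecture}, arXiv preprint (2025).

\bibitem{FPS} J.~Fox, J.~Pach, and A.~Suk, \emph{Immersions and Albertson's conjecture}, Proc. 41st International Symposium on Computational Geometry (SoCG 2025), and its extended arXiv version.

\bibitem{Gal} T.~Gallai, \emph{Kritische Graphen II}, Magyar Tud. Akad. Mat. Kutat\'o Int. K\"ozl. \textbf{8} (1963), 373--395.

\bibitem{GLW} G.~Gauthier, T.-N. Le, and P.~Wollan, \emph{Forcing clique immersions through chromatic number}, European J. Combin. \textbf{81} (2019), 98--118.

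\bibitem{GH} A.~Gir\~ao and R.~Hancock, \emph{Immersions of directed graphs in tournaments}, arXiv:2305.06204 (2023).

\bibitem{Guy} R.~K. Guy, \emph{Crossing numbers of graphs}, Graph Theory and Applications, Lecture Notes in Math., vol. 303, Springer, 1972, pp.~111--124.

\bibitem{Lei} F.~T. Leighton, \emph{New lower bound techniques for VLSI}, Math. Systems Theory \textbf{17} (1984), 47--70.

\bibitem{OAI} OpenAI, \emph{The crossing number of complete graphs}, preprint, github.com/openai/math (2026).

\bibitem{OZ} B.~Oporowski and D.~Zhao, \emph{Coloring graphs with crossings}, Discrete Math. \textbf{309} (2009), 2948--2951.

\end{thebibliography}
\end{document}
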